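\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}
\newcommand{\cH}{\mathcal H}\newcommand{\cS}{\mathcal S}\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}\newcommand{\cN}{\mathcal N}\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}\newcommand{\cT}{\mathcal T}\newcommand{\cE}{\mathcal E}
\DeclareMathOperator{\Per}{Per}\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\rank}{rank}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

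\title{The transfer principle in every stratum of abelian differentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
In any connected component of a stratum of abelian differentials with at least two zeros, we prove that an isoperiodic leaf is determined by its periods, once finitely many proper invariant subvarieties have been removed. No assumption is made on the periods. This extends the transfer principle of Calsamiglia, Deroin and Francaviglia to all these strata and answers a question of Winsor. For discrete periods we obtain irreducibility and monodromy theorems for Hurwitz spaces of coverings of an elliptic curve, even with only two branch points.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}
Let $\kappa=(k_1,\dots,k_n)$ be a partition of $2g-2$, and let $\cH(\kappa)$ be the stratum of holomorphic one-forms $(X,\omega)$ of genus $g$ with zeros of orders $k_1,\dots,k_n$. One can move the zeros relative to each other without changing the integrals of $\omega$ over closed curves. These deformations form the leaves of the \emph{isoperiodic foliation}, which have complex dimension $n-1$. The basic question is whether a leaf is determined by its periods.

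Calsamiglia, Deroin and Francaviglia \cite{CDF} proved that it is when all the zeros are simple, apart from double coverings of elliptic curves. Questions about the foliation then become questions about a linear action of $\Sp(2g,\Z)$. They called this the \emph{transfer principle}, and they asked what happens in the other strata.

We prove the transfer principle in every component of every stratum with $n\ge2$. When $n=2$ the leaves are only curves, in a space of dimension $2g+1$. Even then the periods determine the leaf, outside a proper algebraic subvariety which does not depend on the periods.

\subsection{Statement of results}
Let $H=\Z^{2g}$, with symplectic form $u\cdot v$ and symplectic basis $e_1,f_1,\dots,e_g,f_g$. Put $\Gamma=\Sp(H)$ and $G=\mathrm{GL}_2^+(\R)$. Both groups act on the period domain
\[
\cP_g=\{p\in\Hom(H,\C):\vol(p)>0\},\qquad \vol(p)=\sum_i\Im\big(\overline{p(e_i)}\,p(f_i)\big).
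\]
We call $p$ \emph{discrete} if $p(H)$ is a lattice. Its \emph{degree} is then $\vol(p)/\mathrm{area}(\C/p(H))$.

The \emph{marked stratum} $\cS(\kappa)$ is the manifold of forms in $\cH(\kappa)$ equipped with a symplectic isomorphism $H\to H_1(X,\Z)$. Integration defines an equivariant submersion $\Per:\cS(\kappa)\to\cP_g$, and the leaves are the connected components of its fibers. Throughout, $\cC$ is a connected component of $\cH(\kappa)$, and $M$ is a connected component of its preimage in $\cS(\kappa)$. The stabilizer $\Gamma_M\subset\Gamma$ of $M$ is the monodromy group of $\cC$.

An \emph{invariant subvariety} is the closure of a $G$-orbit in $\cC$. It is linear in period coordinates \cite{EMM} and algebraic \cite{Fil2}. It is \emph{saturated} if it is a union of leaves. Our main result is the following.

\begin{theorem}\label{t:main}
Let $\cC$ be a connected component of a stratum with at least two zeros. There is a finite union $\cN\subsetneq\cC$ of saturated invariant subvarieties such that, for every $p\in\cP_g$, the set of points of $M\cap\Per^{-1}(p)$ that do not lie over $\cN$ is connected.

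If $g\ge3$, there is $d_0=d_0(\cC)$ such that this set is non-empty unless $p$ is discrete of degree at most $d_0$.
\end{theorem}

An exceptional set is necessary: Winsor \cite[Theorem 1.5]{Win1} found fibers with infinitely many components. The first corollary shows that, for non-discrete periods, saturated invariant subvarieties are exactly the obstruction. Its last assertion answers \cite[Question 1.10]{Win1}.

\begin{corollary}\label{c:nondiscrete}
Let $g\ge3$ and let $p$ be non-discrete. Exactly one component of $M\cap\Per^{-1}(p)$ does not lie over a proper invariant subvariety. The fiber is connected if and only if none of its points lies over a proper saturated invariant subvariety. In particular, two points of $M$ with the same periods and with dense $G$-orbits in $\cC$ lie on the same leaf.
\end{corollary}

Now let $E=\C/\Lambda$, and let $p:H\to\Lambda$ be a surjection of degree $d$. All such surjections lie in one $\Gamma$-orbit \cite[Lemma 9.1]{CDF}. The forms of $\cC$ with these periods make up a Hurwitz space $\mathrm{Hur}_d(E,\cC)$. It parametrizes coverings $X\to E$ of degree $d$, up to translation, which are surjective in homology and have exactly $n$ ramification points, of indices $k_i+1$.

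\begin{corollary}\label{c:hurwitz}
Let $g\geq 3$ and $d>d_0$. The components of $\mathrm{Hur}_d(E,\cC)$ not contained in $\cN$ are in bijection with $\Gamma_M\backslash\Gamma/\Stab(p)$. The homological monodromy group of the component attached to $\gamma\in\Gamma$ is $\Gamma_M\cap\Stab(\gamma p)$.
\end{corollary}

If the stratum is connected then $\Gamma_M=\Gamma$ \cite{GR}. There is then exactly one such component, and its monodromy group is all of $\Stab(p)$.

\begin{corollary}[Transfer principle]\label{c:transfer}
The period map induces a homeomorphism from the space of leaves of $\cC\setminus\cN$ onto $\Gamma_M\backslash\cU$, where $\cU\subset\cP_g$ is open and dense.
\end{corollary}

Closures of leaves in $\cC\setminus\cN$, for instance, can thus be read off from closures of orbits of the arithmetic group $\Gamma_M$. Finally, when there is a simple zero we can say what the exceptional forms are.

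\begin{theorem}\label{t:simple}
Suppose that $g\ge3$ and that some $k_i$ equals $1$. Then every form in $\cN$ is pulled back from a curve of lower genus. Hence two points of $\cS(\kappa)$ which are not such pull-backs lie on the same leaf if and only if they have the same periods. In particular, the fiber over every injective $p$ is connected.
\end{theorem}

\subsection{Strategy of the proof of Theorem \ref{t:main}}
We do not try to deform a given form to a model. Instead we choose one leaf for each period, continuously and equivariantly under a congruence subgroup. The chosen leaves fill an open $G$-invariant set, and by \cite{EMM} its complement is a finite union of invariant subvarieties.

The choice is made by induction on the genus, in strata with two zeros. First we attach a thin cylinder to forms of genus $g-1$. This gives a choice which is equivariant under a congruence subgroup of the stabilizer of the core curve. Then we prove a rigidity statement: such a choice gives one that is equivariant under a congruence subgroup of $\Gamma$. The difficulty is that equivariance must hold at every period, not only at generic ones, so all the algebraic arguments have to be uniform in $p$.

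\subsection{Notes and references}
McMullen \cite{McM} proved connectedness of the fibers in the principal strata of genus two and three, and \cite{CDF} treats all principal strata. In other strata the best previous result is due to Winsor \cite{Win1}. It applies to connected strata and to the non-hyperelliptic component of $\cH(g-1,g-1)$ with $g$ even. It requires $p$ to be injective and parallel periods to be commensurable. For the same components, Winsor \cite{Win3} recently classified the closures of leaves outside a proper subvariety. That result does not say how many leaves have given periods. The use of \cite{EMM} to confine the exceptional leaves comes from \cite{Win1,Win2,Win3}.

Ergodicity of the foliation is proved in \cite{CDF,Ham,Win1,CW}, and the image of $\Per$ on strata is found in \cite{BJJP,LF}. Orbit closures in $\cP_g$ were classified by Kapovich \cite{Kap}. Irreducibility theorems for coverings of elliptic curves, such as \cite{Buj,Kan}, assume simple branching, or many simple branch points compared with the degree.

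Our surgeries come from \cite{KZ,EMZ,MZ}. The rigidity statement is modelled on the classical generation theorems for congruence subgroups \cite{BMS}. The residue computation behind Theorem \ref{t:simple} is close to those of \cite{Mol,Yang}.

Our proof gives no effective bound for $d_0$. We do not classify the saturated invariant subvarieties of strata without a simple zero.

\subsection{Organization of the paper}
Section \ref{s:guide} reformulates the main theorem and states the two steps of its proof. Section \ref{s:period} deduces the results above from the reformulation. Section \ref{s:surgery} contains the geometry and Section \ref{s:algebra} the algebra. The two steps are carried out in Sections \ref{s:step1} and \ref{s:step2}. Two technical proofs are left to the appendices.

\section{Detailed guideline for the proof of Theorem \ref{t:main}}\label{s:guide}

Let $\cL(M)$ be the space of leaves of $M$, with the quotient topology. A small transversal embeds in it as an open set, so $\cL(M)\to\cP_g$ is a local homeomorphism. \emph{Sections} of this map are always assumed continuous. Two sections agree on an open set. This set need not be closed, because $\cL(M)$ need not be Hausdorff. For $\gamma\in\Gamma$ we write $\gamma p=p\circ\gamma^{-1}$, and $\gamma\sigma$ denotes the section $p\mapsto\gamma\sigma(\gamma^{-1}p)$.

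\begin{remark}\label{r:auto}
Let $(h_t)$ be a path in $G$ starting at the identity, such that $h_tp$ stays in the domain of a section $\sigma$. Then $\sigma(h_1p)=h_1\sigma(p)$, since this holds for short paths. In particular a section over a $G$-invariant set is $G$-equivariant. On coverings of strata the same holds for the universal cover of $G$.
\end{remark}

Let $\Gamma(k)$ be the principal congruence subgroup of level $k$. For $F\subset H$, let $\Gamma_F(k)$ be its subgroup fixing every element of $F$.

\begin{definition}
A subset of $\cP_g$ is \emph{large} if it is open, non-empty, and invariant under $G$ and some $\Gamma(k)$. A \emph{transfer section} for $M$ is a section of $\cL(M)$ over a large set which is equivariant under some $\Gamma(k)$.
\end{definition}

\begin{theorem}\label{t:section}
If $\kappa$ has at least two parts, every component of $\cS(\kappa)$ has a transfer section.
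\end{theorem}

The components over a given $\cC$ are permuted by $\Gamma$, so it is enough to treat one of them. The inductive step consists of the following two propositions.

\begin{proposition}\label{p:step1}
Let $g\ge3$, and assume Theorem \ref{t:section} for strata with two zeros in genus $g-1$. Let $\cC$ be a component of a stratum with two zeros in genus $g$. Then, for some $M$ over $\cC$ and some $k$, there is a $\Gamma_{e_1}(k)$-equivariant section of $\cL(M)$ over a non-empty open set invariant under $G\times\Gamma_{e_1}(k)$.
\end{proposition}

\begin{proposition}\label{p:step2}
Let $g\ge3$. If $\cL(M)$ has a section as in Proposition \ref{p:step1}, then $M$ has a transfer section.
\end{proposition}

\section{The period map on marked strata}\label{s:period}

\subsection{Results that we use}
Let $g\ge2$, and let $\cP_g^1\simeq\Sp(2g,\R)/\Sp(2g-2,\R)$ be the set of periods of volume one.
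\begin{enumerate}
\item[(A)] A closed $G$-invariant subset of $\cC$ is a finite union of invariant subvarieties \cite{EMM}. The proper ones have real codimension at least two. So a non-empty open subset of $M$ invariant under $G\times\Gamma_M$ is connected and dense.
\item[(B)] The group $\Gamma(k)$ acts ergodically on $\cP^1_g$ \cite{Moo}. The orbit of $p$ under $G\times\Gamma$ is dense in $\cP_g$, unless the plane spanned by $\Re p$ and $\Im p$ is rational, or $g=2$ and this plane is defined over a quadratic field. This follows from the list of orbit closures in \cite{Kap} and \cite[Proposition 3.10]{CDF}.
\item[(C)] Every finite index subgroup of $\Gamma$ contains some $\Gamma(k)$, and $H^1(\Gamma(k),\Q^{2g})=0$ \cite{BMS}.
\item[(D)] On a non-empty invariant open subset of a finite cover of a stratum, the bundle of relative homology groups has no non-zero flat section $r$. Indeed $\Re\int_r\omega$ would be non-zero almost everywhere and multiplied by $e^t$ under the Teichm\"uller flow. This contradicts Poincar\'e recurrence for the Masur--Veech measure.
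\end{enumerate}

\begin{lemma}\label{l:large}
Finite intersections of large sets are large. A large set $\cU$ is dense, connected and simply connected. For every non-zero $y\in\Hom(H,\R)$, the slice $\{x:x+iy\in\cU\}$ is non-empty and connected. If $g\ge3$, the complement of $\cU$ consists of discrete periods of bounded degree.
\end{lemma}

\begin{proof}
Large sets are dense by ergodicity, which gives the first claim. In particular $\cU$ contains a $\Gamma$-invariant large set $\cU'$. By (B), the complement of $\cU'$ is a countable union of $G$-orbits, each of codimension $4g-4\ge4$. The space $\cP_g$ has the homotopy type of $S^{2g-1}$. By transversality, $\cU$ is connected and simply connected. A slice is a half-space of $\R^{2g}$ minus a closed set contained in countably many two-dimensional planes, so it is connected.

If $g\ge3$, the periods outside $\cU'$ are discrete. Apply (A) to the set of forms of the principal stratum with these periods. Each degree defines a closed set, so only finitely many degrees occur there. Every discrete period of degree at least two occurs in the principal stratum, by Haupt's theorem \cite{Kap,CDF}.
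\end{proof}

\subsection{Finite covers and splitting of zeros}
A \emph{prong} is a germ of geodesic ray at a zero. We write $\cS^*(\kappa)$ for a finite cover of $\cS(\kappa)$ obtained by labelling the zeros and possibly choosing prongs in prescribed directions.

\begin{lemma}\label{l:cover}
Let $\sigma$ be a transfer section for $M$, and let $M'\to M$ be a finite covering. Over some large set, the leaves of $M'$ lying above $\sigma$ form finitely many disjoint sections. Consequently, if Theorem \ref{t:section} holds for $\cS(\kappa)$, then it holds for $\cS^*(\kappa)$. The first assertion also holds when $M$ is a component of $\cS^*(\kappa)$.
\end{lemma}

\begin{proof}
Take a small transversal through a point of $\sigma(p)$, and let $t_1,\dots,t_r$ be its lifts. For $p'$ near $p$, every leaf above $\sigma(p')$ contains some $t_i(p')$. It is an open condition on $p'$ that $t_i(p')$ and $t_j(p')$ lie on the same leaf. So the number of leaves above $\sigma(p)$ is upper semicontinuous. It is also invariant, so it is minimal on a large set. Over this set the leaves above $\sigma$ form a finite covering, which is trivial by Lemma \ref{l:large}.

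When $M'$ is the preimage of $M$ in $\cS^*(\kappa)$, the group $\Gamma(k)$ permutes the sheets. By (C) a congruence subgroup fixes all of them, and every component of $M'$ contains one.
\end{proof}

Suppose that $\kappa'$ is obtained by grouping the parts of $\kappa$ and summing each group. To split a zero of order $j$, one replaces its flat chart $z^{j+1}$ by a nearby polynomial. This does not change the periods. It identifies a neighborhood of a point of $\cS(\kappa')$ in the Hodge bundle with the product of a neighborhood in $\cS(\kappa')$ and spaces of polynomials. The polynomials with prescribed critical multiplicities form a set which is locally connected at $z^{j+1}$; see \cite{KZ} and \cite[Section 3]{CDF}.

Hence all small splittings of a given form, with a given grouping, lie on one leaf of $\cS(\kappa)$. This defines a continuous $\Gamma$-equivariant map over $\cP_g$,
\begin{equation}\label{e:split}
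\cL(\cS^*(\kappa'))\longrightarrow\cL(\cS(\kappa)).
\end{equation}
Every component of $\cH(\kappa)$ is adjacent to $\cH(2g-2)$ \cite{KZ}, and a single zero can be split in two stages. So the image of \eqref{e:split} meets every component.

\subsection{Theorem \ref{t:section} implies Theorem \ref{t:main} and its corollaries}\label{ss:deduce}
Let $\sigma$ be a transfer section for $M$. Then $\Gamma_M$ contains $\Gamma(k)$, so $\sigma$ has finitely many translates under $\Gamma_M$. Two of them agree on a set which is empty or large. There is therefore a $\Gamma$-invariant large set $\cU$ on which all of them are defined, and any two are equal or disjoint.

The union of their leaves is open in $M$ and invariant under $G\times\Gamma_M$. By (A) it is connected, so all the translates are equal. Its complement is the preimage of a finite union $\cN$ of proper invariant subvarieties. The set $\cN$ is a union of leaves and is locally a finite union of linear subspaces, so its irreducible components are saturated. The part of $M\cap\Per^{-1}(p)$ not over $\cN$ is the leaf $\sigma(p)$ if $p\in\cU$, and is empty otherwise.

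With Lemma \ref{l:large}, this proves Theorem \ref{t:main} and Corollary \ref{c:transfer}. Corollary \ref{c:hurwitz} follows, since $\sigma(p)$ and $p$ have the same stabilizer in $\Gamma_M$.

Let $g\ge3$ and let $p$ be non-discrete. Then $p$ lies in every large set, so its orbit under $G\times\Gamma_M$ is dense. The orbit of the leaf $\sigma(p)$ is then dense in $M$. Thus $\sigma(p)$ lies over no proper invariant subvariety, and it avoids the saturated ones. All other leaves of the fiber lie over $\cN$. Forms with dense orbit have non-discrete periods, so Corollary \ref{c:nondiscrete} follows. \qed

\subsection{Proof of Theorem \ref{t:simple}}
Let $(X,\omega)$ lie in a proper saturated invariant subvariety. Let $V\subset H^1(X,\R)$ be the projection of the real tangent space to a local branch. Since the subvariety is proper and saturated, $V\neq H^1(X,\R)$. By \cite{Wri,Fil1}, the Galois conjugates of $V$ and their orthogonal complement split $H^1$ into orthogonal variations of Hodge structure.

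If $V$ is a rational plane, then $X$ covers a torus and we are done. If $\dim V\ge4$, we use the splitting $V\oplus V^\perp$. If $V$ is an irrational plane, we use $V\oplus V'\oplus(V+V')^\perp$, where $V'$ is a conjugate of $V$. The last summand is non-zero because $g\ge3$.

Move a simple zero as follows. Replace a disc around it by
\[
D_t=\{(w,u):u^2=w-t,\ |w|<\epsilon\},\qquad\omega=dw,
\]
and leave the rest of the surface unchanged. Call the new surface $X_t$ and the moving zero $z_t$. By Rauch's formula, the derivative of the Hodge structure is a non-zero multiple of the pairing $(\alpha,\beta)\mapsto\operatorname{Res}_{z_t}\alpha\beta/\omega$. It vanishes on forms from different summands. So in all summands but at most one, all holomorphic forms vanish at $z_t$. By analyticity the exceptional summand does not depend on $t$, and the other summands have constant Hodge structure. In both cases we obtain holomorphic forms $\beta_t$ with constant periods, not proportional to $\omega$, and vanishing at $z_t$.

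On $D_t$ write $\beta_t=d\big(A(w,t)+uB(w,t)\big)$ with $A$ and $B$ holomorphic. Then $B(t,t)=0$. The $t$-derivative of $A+uB$ at fixed $w$ is $A_t+uB_t-B/2u$, which is therefore holomorphic on $D_t$. So $\partial_t\beta_t$ is a holomorphic form without periods, and it vanishes. It follows that $(w-t)B(w,t)^2$ is independent of $t$. It vanishes at $w=t$, so $B=0$.

Thus the non-constant function $h=\beta_0/\omega$, and also $h'=dh/\omega$, are functions of $w$ on $D_0$. They generate a proper subfield of $\C(X)$, and $\omega=dh/h'$ is pulled back from the corresponding curve. The remaining assertions follow from Theorem \ref{t:main}, because $\cS(\kappa)$ is connected \cite{KZ,GR} and a pull-back has non-injective periods. \qed

\section{Surgeries and a bordification}\label{s:surgery}

In this section $g\ge3$ and $\kappa=(a,b)$ with $a\ge b\ge1$. Put $e=e_1$, and let $L$ be spanned by the $e_i,f_i$ with $i\ge2$. Then $e^\perp=\Z e\oplus L$. Put $\Delta=\Sp(L)$ and $L^*=\Hom(L,\Z)$.

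The stabilizer of $e$ in $\Gamma$ acts on $e^\perp$ through $P=L^*\rtimes\Delta$, where $\alpha\in L^*$ acts on $L$ by $v\mapsto v+\alpha(v)e$. The kernel of this action is generated by the transvection $T$ along $e$. Put $P(k)=kL^*\rtimes\Delta(k)$.

Let $Q$ be the half-space of homomorphisms $q:e^\perp\to\C$ with $q(e)$ real and non-negative. We use the coordinates $\lambda=q(e)$ and $x+iy=q|_L$. An element $\alpha\in L^*$ acts by $x\mapsto x-\lambda\alpha$. The boundary $\{\lambda=0\}$ contains $\cP_{g-1}$.

\subsection{Two ways to attach a thin cylinder}
Each construction starts from a form $Y$ of genus $g-1$ with zeros $z_1,z_2$. It produces a surface $X_0$ with two horizontal boundary loops of small length $\lambda$. Gluing a horizontal cylinder to these loops gives a form in $\cH(a,b)$.

\emph{Type I.} Let $a\ge3$ and $Y\in\cH(a-2,b)$, and choose a rightward horizontal prong at $z_1$. Cut along the segment of length $\lambda$ in this prong, and identify its two ends.

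\emph{Type II.} Let $Y\in\cH(a-1,b-1)$, where $z_2$ is a marked regular point if $b=1$. Choose a downward vertical prong at one of $z_1,z_2$, and an upward one at the other. Each is the axis of an open sector of angle $\pi$, which we call \emph{marked}. We open a hole at $z_i$ by inserting a horizontal boundary segment between the two sides of the marked sector. Both ends of this segment are $z_i$.

To do this globally, triangulate $Y$ by saddle connections. At each $z_i$, some edge starts in the marked sector. Double this edge, and insert between the two copies a degenerate triangle whose third side lies at $z_i$ and is left free. The result triangulates a topological surface $X_0$ with two boundary loops. Take a class in $H^1(X_0,\{z_1,z_2\};\C)$ which is close to the class of $Y$ and has value $\lambda\ge0$ on the loops. If $\lambda>0$, it determines positively oriented triangles, hence a translation surface. If $\lambda=0$, it determines a form near $Y$, with prongs. We call this family a \emph{chart}.

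\begin{lemma}\label{l:charts}
Two charts for the same form and prongs describe the same surfaces near their center, with the same periods.
\end{lemma}

\begin{proof}
In any chart, a neighborhood of the hole is obtained by widening the marked sector by $\lambda$, whichever edge was doubled. Let $\eta$ be an edge of the second triangulation, and develop the chain of triangles of the first one along $\eta$. The interior of $\eta$ meets no vertex, so $\eta$ persists for all nearby parameters. If $\eta$ starts in a marked sector, it persists twice, once from each end of the hole, and the two copies bound a thin triangle.

Keep both copies of the edges doubled in the second chart. Start every other edge of a marked sector from the end of the hole on its own side. This realizes the second triangulation on each nearby surface of the first chart.
\end{proof}

A \emph{marking} of $X_0$ is an isomorphism $e^\perp\to H_1(X_0,\Z)$ which preserves intersections and sends $e$ to the class of the loops. Let $\cT_{\rm I}$ and $\cT_{\rm II}$ be the spaces of marked surfaces $X_0$ of each type, including the degenerate ones with $\lambda=0$. They are manifolds with boundary, and $P$ acts on them. Periods define equivariant submersions to $Q$, which are linear in the charts.

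The boundary $\partial\cT_{\rm II}$ is a principal $L^*$-covering of $\cS^*(a-1,b-1)$. In type I we have $H_1(X_0)=\Z e\oplus H_1(Y)$ canonically. So $\partial\cT_{\rm I}$ contains a $\Delta$-invariant copy of $\cS^*(a-2,b)$.

\begin{lemma}\label{l:components}
If $b\ge2$, every component of $\cH(a,b)$ is obtained from a component of $\partial\cT_{\rm II}$. If $b=1$, the stratum is connected.
\end{lemma}

\begin{proof}
Components are classified by hyperellipticity and spin parity \cite{KZ}, which gives the second claim. Suppose that $a$ and $b$ are even. Turning one prong by $2\pi$ changes by one the index of a curve crossing the cylinder once, and the core curve has index zero. So the parity changes, and both parities arise from any given $Y$.

Suppose that $a=b$. Take $Y$ in the hyperelliptic component, with prongs exchanged by the involution, and use an invariant triangulation. The involution acts by $-1$ on $H_1(X_0,\{z_1,z_2\})$. It therefore persists in the chart and extends over the cylinder, so we obtain the hyperelliptic component. Conversely, a hyperelliptic involution preserves the cylinder and passes to the limit $Y$. So for $a\ge3$ a non-hyperelliptic $Y$ gives the other components. For $a=2$, parity already separates the two components.
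\end{proof}

\subsection{Germs of sections along the boundary}
Let $X_0$ be marked, with $\lambda>0$. Let $p\in\cP_g$ extend its periods, with $\vol(p)>\mathrm{area}(X_0)$. There is a unique point of $\cS(\kappa)$ with periods $p$ obtained by gluing a cylinder to $X_0$ and extending the marking. The cylinder has height $(\vol(p)-\mathrm{area}(X_0))/\lambda$.

For $U\subset Q$ open and $C>0$, put
\[
D(U,C)=\{p\in\cP_g:\ p|_{e^\perp}\in U,\ p(e)>0,\ \vol(p)>C\}.
\]
For $q\in\cP_{g-1}$, consider the $T$-equivariant sections of $\cL(\cS(\kappa))$ over sets $D(U,C)$ with $q\in U$. Identify two of them if they agree on a smaller set of this kind. The resulting germs form a sheaf $\cE$ on $\cP_{g-1}$, on which $P$ acts. Each germ takes values in one component of $\cS(\kappa)$, which depends on the germ in a locally constant way.

Let $\cT$ be either of our two spaces. A point of $\partial\cT$ defines a germ: take a small transversal through it, and glue cylinders. This germ depends only on the leaf of the point. Indeed, a compact path in that leaf extends to paths in the nearby leaves of $\cT$, along which the area is bounded. For large volume they glue to isoperiodic paths in $\cS(\kappa)$. We thus have continuous $P$-equivariant maps
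\[
\cL(\partial\cT_{\rm I})\longrightarrow\cE\longleftarrow\cL(\partial\cT_{\rm II}).
\]

The next lemma relates the two types. Recall the \emph{Schiffer variation}: take two segments with the same holonomy which leave a zero at angle $2\pi$, cut along them, and reglue crosswise. This splits off a simple zero and does not change the periods.

\begin{lemma}\label{l:link}
Let $b=1$. Suppose that $Y\in\cH(a-2,1)$ is obtained from $Y_0\in\cH(a-1)$ by a Schiffer variation along two short upward segments, which splits off $z_2$. Then the germ of any point of $\partial\cT_{\rm I}$ over $Y$ is fixed by $L^*$.
\end{lemma}

\begin{proof}
The chosen prong of $Y$ comes from a prong at the zero $z$ of $Y_0$, outside the sector between the two segments. Cut a slit $[z,z']$ of length $\lambda$ in this prong, identify $z$ with $z'$, and glue in a tall cylinder. We get a form $X\in\cH(2g-2)$. The given Schiffer variation commutes with this surgery, so it takes $X$ to the type I surface over $Y$.

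There is another Schiffer variation of $X$. The upward prong entering the cylinder and the upward prong at $z'$ form an angle $2\pi$. Perform the variation along them, with a small length $s$ independent of $\lambda$. It removes a $\lambda\times s$ rectangle from the bottom of the cylinder and inserts it in $Y_0$ along the segment $[z',z'+is]$.

The rest of the cylinder is attached to two loops. One is the top of the rectangle, based at the new simple zero. The other is the upper side of the slit, based at $z$. So the complement of the cylinder is of type II. It differs from $Y_0$ only within distance $O(\lambda)$ of $[z,z+is]$, and a triangulation containing this segment persists on it. As $\lambda\to0$ it tends to a point $\xi\in\partial\cT_{\rm II}$ over $(Y_0,z,z+is)$.

By the discussion before \eqref{e:split}, the two splittings of $X$ lie on the same leaf. The construction is uniform for forms near $Y_0$, whose periods fill an open set. So the germ in the statement equals the germ of $\xi$.

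Finally, moving the marked point around a loop $\delta$ in $Y_0\setminus\{z\}$ is a path in the leaf of $\xi$. It changes the marking by $v\mapsto v\pm(v\cdot\delta)e$. So $L^*$ fixes this leaf.
\end{proof}

\subsection{An equivariant section along the boundary}

\begin{proposition}\label{p:boundary}
Under the hypotheses of Proposition \ref{p:step1}, the sheaf $\cE$ has a $P(k)$-equivariant section $\tau$ over a large subset of $\cP_{g-1}$, with values over $\cC$.
\end{proposition}

\begin{proof}
\emph{Case $b=1$.} By Lemma \ref{l:cover}, a component of $\cS^*(a-2,1)\subset\partial\cT_{\rm I}$ has a transfer section $\sigma$. Let $\tau$ be its image in $\cE$. A leaf contains a form $Y$ as in Lemma \ref{l:link} exactly when it contains the small splittings of some form with a single zero. Such leaves fill a non-empty open set invariant under $G$ and $\Delta$, which is dense by (A). So $\sigma(q)$ is such a leaf for all $q$ in a large set. There $\tau$ is equivariant under $L^*\rtimes\Delta(k)$.

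\emph{Case $b\ge2$.} Choose a component of $\partial\cT_{\rm II}$ by Lemma \ref{l:components}. Let $\sigma$ be a transfer section, over $\cU$, for its image in $\cS^*(a-1,b-1)$. For $q\in\cU$, the group $L^*$ permutes transitively the leaves above $\sigma(q)$. Let $I(q)\subset L^*$ be their common stabilizer. An element of $I(q)$ lies in $I(q')$ for all $q'$ near $q$. Moreover $I$ is $G$-invariant and $\Delta(k)$-equivariant.

Suppose that $I(q)=0$ for all $q$. Then the leaves above $\sigma$ form a principal $L^*$-covering of $\cU$, which is trivial by Lemma \ref{l:large}. The stabilizer of a sheet in $L^*\rtimes\Delta(k)$ is the graph of a cocycle. By (C), it fixes a linear form $r:e^\perp\to\Q$ with $r(e)=1$. Through the markings in this sheet, $r$ defines a non-zero flat section of
\[
H^1(Y\setminus\{z_1,z_2\};\Q)\simeq H_1(Y,\{z_1,z_2\};\Q)
\]
over the union of the leaves $\sigma(q)$. This section descends to the quotient by $\Delta(k)$, which contradicts (D).

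So the maximal rank of $I(q)$ is positive. It is attained on a large set, where $I(q)\otimes\Q$ is locally constant, hence constant. This subspace is $\Delta(k)$-invariant, so it is all of $L^*\otimes\Q$. For some $j\geq 1$, the set of $q$ with $jL^*\subset I(q)$ is therefore large.

Over this set, the leaves above $\sigma$ in $\partial\cT_{\rm II}$ are the same as those in the finite cover $\partial\cT_{\rm II}/jL^*$. By Lemma \ref{l:cover} they form finitely many disjoint sections over a smaller large set. The stabilizer of one of them has finite index in $P$, so by (C) it contains some $P(k')$. Let $\tau$ be the image of this section in $\cE$.
\end{proof}

\section{Period homomorphisms and vectors in general position}\label{s:algebra}

We treat real and complex periods together. Let $\K$ be $\R$ or $\C$, of real dimension $w$, and suppose that $g\ge w+1$. Let $p:H\to\K$ be a non-zero homomorphism, with $\vol(p)>0$ if $w=2$.

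We identify a real linear form $\xi$ on $\K$ with the vector of $H_\R$ such that $\xi\cdot v=\xi(p(v))$ for all $v$. These vectors form a subspace $W\subset H_\R$ of dimension $w$, which is symplectic if $w=2$. We give $W$ the Euclidean norm of linear forms on $\K$.

\subsection{Free sets and generic vectors}
For a finite set $F\subset H$, let $F^\perp$ be its orthogonal in $H$, and put
\[
S(F)=W\cap(H+\R F).
\]
This is the group of linear forms which are integral on $p(F^\perp)$. It grows with $F$.

\begin{definition}
The set $F$ is \emph{$R$-free} if $S(F)$ has no non-zero element of norm at most $R$.
\end{definition}

The closure of $p(F^\perp)$ is the annihilator of $S(F)$. So if $F$ is $R$-free, then $p(F^\perp)$ meets every ball of radius $2/R$. Being $R$-free is an open condition on $p$. Indeed $p(F^\perp)$ spans $\K$, so for nearby periods the non-zero elements of $S(F)$ stay away from zero, and one can pass to limits.

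For $c\in H$, let $A_c$ be the real span of $c$ and $S(c)$. It is a rational subspace of $W+\R c$. For $v\in H$, let $n_c(v)$ be the divisibility of the image of $v$ in the lattice $H/(H\cap A_c)$.

\begin{lemma}\label{l:generic}
There is a rational subspace $E_c\supset A_c$, of dimension at most $2w+1$, such that for $v\in H\setminus E_c$
\[
n_c(v)\,S(c,v)\subset S(c)\qquad\text{and}\qquad n_c(v)\,S(v)\subset S(\emptyset).
\]
If $\dim E_c=2w+1$, then $W\subset E_c$.
\end{lemma}

\begin{proof}
Let $W'$ be the set of elements of $W$ that lie in the real span of $c$ and two vectors of $H$. Choose in $W'$ a basis of its span. Let $E_c$ be spanned by $c$ and by the two vectors attached to each basis element. Then $E_c\supset W'\supset S(c)$, and the claims on the dimension hold.

Let $\xi=h+rc+sv\in S(c,v)$, with $h\in H$. Then $\xi\in W'\subset E_c$. Reducing modulo $E_c$ shows that $s$ is rational. So a non-zero multiple of $\xi$ lies in $S(c)$, and $\xi\in A_c$. Reducing modulo $A_c$ now gives $n_c(v)s\in\Z$. This proves the first inclusion, and the case $r=0$ proves the second.
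\end{proof}

We say that $v$ is \emph{$n$-generic for $c$} if $v\notin E_c$ and $n_c(v)$ divides $n$. Such a $v$ is non-zero modulo every prime not dividing $n$. If $c$ is primitive, then $c$ and $v$ are independent modulo these primes.

The next proposition is proved in Appendix I. What matters is that $R$ does not depend on $p$ or on the vectors.

\begin{proposition}\label{p:select}
Given integers $m,j\ge1$ and a ball $B\subset\K$, there is $R$ with the following property. Let $c_1,c_2\in H$, and assume one of the following.
\begin{enumerate}
\item[(a)] $F=\emptyset$, each $\{c_i\}$ is $R$-free, and $p(c_i)\ne0$ if $w=1$.
\item[(b)] $w=2$, the set $F=\{c_1,c_2\}$ is $R$-free, $p(c_i)\neq0$, and $jS(F)\subset S(c_1)\cap S(c_2)$. Moreover, either $c_1=c_2$ or $|\det(p(c_1),p(c_2))|<\vol(p)\,|c_1\cdot c_2|$.
\end{enumerate}
Then every coset of $mF^\perp$ in $F^\perp$ contains a vector $v$ with $p(v)\in B$ which is $2m^2j$-generic for both $c_1$ and $c_2$.
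\end{proposition}

\subsection{Words that keep a real period bounded}
Let $\|y\|$ be the largest absolute value of $y\in\Hom(H,\R)$ on the standard basis. We will apply the following lemma in genus $g-1$.

\begin{lemma}\label{l:words}
Let $g\ge2$ and $k\ge1$. There are a finite set $\Sigma\subset\Gamma(k)$ and a constant $C_0$ with the following property. For all $y\ne0$ and $\gamma\in\Gamma(k)$, there are $1=\gamma_0,\gamma_1,\dots,\gamma_r=\gamma$ such that
\[
\gamma_{i+1}\gamma_i^{-1}\in\Sigma\qquad\text{and}\qquad\|\gamma_iy\|\le C_0\max(\|y\|,\|\gamma y\|).
\]
\end{lemma}

\begin{proof}
It suffices to treat $k=1$, since one can then multiply each $\gamma_i$ on the left by a coset representative. The \emph{size} of a symplectic basis is the maximum of $|y|$ on it. We must join any two bases of size at most $1$ by a chain of bases of bounded size, in which consecutive bases differ by a bounded matrix. Here ``bounded'' means bounded in terms of $g$ only.

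\emph{First step: bases of bounded size with the same first vector $c$, where $y(c)\ne0$, can be joined.} Let $f$ be the vector paired with $c$. We may add $\pm c$ to $f$. We may also add $\pm c$ to one of the last $2g-2$ vectors, correcting $f$ by the partner of that vector. After each move of the second kind, we use moves of the first kind to make $|y(f)|\le|y(c)|$. In this way we reduce the size to at most $|y(c)|$.

The bases induced on $c^\perp/\Z c$ differ by a word in generators of $\Sp(2g-2,\Z)$. Apply this word letter by letter, reducing after each letter. We end with two bases of size at most $|y(c)|$ which induce the same basis of $c^\perp/\Z c$. They differ by a bounded matrix.

\emph{Second step: changing the first vector.} Call $c$ and $v$ \emph{adjacent} if they form a basis of a primitive isotropic sublattice, and $y(c)$ and $y(v)$ are non-zero and bounded. Complete them to a symplectic basis, and reduce all its other vectors as above. This does not change $v$. We can then exchange the first two symplectic pairs. So it suffices to join, by a chain of adjacent vectors, any two primitive vectors $c_1,c_2$ with $0<|y(c_i)|\le1$.

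\emph{Third step: a chain of length four.} Take $R$ from Proposition \ref{p:select} for $m=2$, $j=1$ and $B=(1,2)$. Put $p=y/2R$. Each $\{c_i\}$ is $R$-free, because $c_i\in c_i^\perp$. We obtain $c^*$, which is $8$-generic for both $c_i$, such that $y(c^*)$ is non-zero and bounded and both $c_i\cdot c^*$ are odd. In particular $c^*$ is primitive.

Fix $i$, and put $K=\{c_i,c^*\}^\perp$ and $N=|c_i\cdot c^*|$. By Lemma \ref{l:generic}, $y(K)$ meets every interval of radius $32$. There is a basis $u,u'$ of a primitive sublattice of $K$ such that $y(u'+tu)$ is non-zero and bounded for all integers $0\le t<N$. If $y(K)$ is cyclic, take $y(u)=0$ and $y(u')$ a generator. Otherwise $y$ is injective on a primitive sublattice of rank two, and Euclid's algorithm gives a basis with arbitrarily small values.

A prime $\ell$ dividing $N$ is odd, and at most two residues $t$ make $u'+tu$ proportional to $c_i$ or $c^*$ modulo $\ell$. For other primes this never happens, since $u'+tu$ is orthogonal to both vectors. By the Chinese remainder theorem, some $u'+tu$ is adjacent to both $c_i$ and $c^*$.
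\end{proof}

\subsection{Open sets invariant under the stabilizer of two vectors}
The following lemma is proved in Appendix II.

\begin{lemma}\label{l:nil}
Let $g\ge3$, and let $O\subset\cP^1_g$ be non-empty, open and invariant under $\Gamma_{e_1,e_2}(k)$. There are a non-empty open set $B\subset\C^2$ and a number $R_0$ such that $O$ contains every $p\in\cP_g^1$ for which $(p(e_1),p(e_2))\in B$ and $\{e_1,e_2\}$ is $R_0$-free.
\end{lemma}

\section{From the boundary to the interior: proof of Proposition \ref{p:step1}}\label{s:step1}

We use the notation of Section \ref{s:surgery}. Let $\tau$ be the section given by Proposition \ref{p:boundary}, defined over $\cU\subset\cP_{g-1}$. Since $\cU$ is connected, its germs take values in a single component $M$. All sections below are $T$-equivariant, so it makes sense to speak of their equivariance under subgroups of $P$.

\emph{Step 1: eliminating the real part.} Let $x_0+iy_0\in\cU$. Represent the germ of $\tau$ at this point by a section $s$ over $D(U,C)$. Here $U=U_x\times U_y\times[0,\epsilon)$, and $U_x$ is an open cube of side greater than $k\epsilon$. The germ is fixed by the standard generators of $kL^*$, each of which shifts one coordinate of $x$ by $k\lambda$. After shrinking the domain, $s$ commutes with these generators wherever both sides are defined.

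Two points of a cube that differ by an element of $k\lambda L^*$ are joined by such shifts within the cube. So $s$ extends uniquely to a $kL^*$-equivariant section over
\begin{equation}\label{e:tube}
x\text{ arbitrary},\qquad y\in U_y,\qquad0<\lambda<\epsilon,\qquad\vol(p)>C.
\end{equation}
Consider the germ of this extension as $U_y$ shrinks to $y_0$, $\epsilon\to0$ and $C\to\infty$. It is locally constant as a function of $x_0$, because $s$ also represents $\tau$ at nearby points. The slices of $\cU$ are non-empty and connected, by Lemma \ref{l:large}. So we get a germ $\hat\tau(y_0)$ for every $y_0\ne0$, and it depends continuously on $y_0$.

The family $\hat\tau$ is $\Delta(k)$-equivariant. It is also equivariant under the matrices $d_t=\mathrm{diag}(1,t)\in G$. For $t$ near $1$ this follows from Remark \ref{r:auto}, and for all $t>0$ by connectedness.

\emph{Step 2: compactness.} Cover the sphere $\|y\|=1$ by finitely many compact sets, on each of which $\hat\tau$ has one representative \eqref{e:tube}. For small $\epsilon$ and large $C$ these representatives agree on the overlaps. Fix $\lambda<\epsilon$. Extending by the matrices $d_t$, we obtain a $kL^*$-equivariant section $s$ over
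\[
D_C=\{p:\ p(e)=\lambda,\ y\neq0,\ \vol(p)>C\|y\|\}.
\]
Let $\Sigma\subset\Delta(k)$ and $C_0$ be given by Lemma \ref{l:words}. For $\gamma\in\Sigma$, the equality $s(\gamma p)=\gamma s(p)$ holds at the level of germs. Since $\Sigma$ is finite and the sphere is compact, it holds for all $p\in D_{C'}$ with $\|y\|=1$, provided $\lambda$ was chosen small enough and $C'$ is large enough. By homogeneity it holds on all of $D_{C'}$.

\emph{Step 3: the whole group.} Put $D=D_{C_0C'}$. Suppose that $\gamma\in\Delta(k)$, and that $p$ and $\gamma p$ lie in $D$. Lemma \ref{l:words} joins $p$ to $\gamma p$ by steps in $\Sigma$ which stay in $D_{C'}$. So $s(\gamma p)=\gamma s(p)$. Both $T$ and $kL^*$ preserve $D$. Hence $s|_D$ extends to a $\Gamma_e(k)$-equivariant section over $\Gamma_e(k)D$.

The stabilizer of $\lambda\in\C$ in $G$ is connected and preserves $D$. By Remark \ref{r:auto} it commutes with $s$. So $s$ extends equivariantly to the open set $G\,\Gamma_e(k)D$. \qed

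\section{Connectedness of the fibers}\label{s:step2}

\subsection{Proof of Proposition \ref{p:step2}}
Let $s$ be the given section.

\emph{Step 1: two translates agree somewhere.} Let $V\subset M$ be the union of the leaves $s(p)$. By (A), $\Gamma_MV$ is connected. So $\Gamma_M$ is generated by the elements $\gamma$ with $\gamma V\cap V\ne\emptyset$. By (D), $\Gamma_M$ does not preserve $\pm e_1$. Hence there is $\gamma$ such that $s$ and $\gamma s$ agree on a non-empty open set, and $c'=\gamma e_1$ is independent of $e_1$.

We can arrange that $e_1\cdot c'=0$. Let a bar denote the projection to $W^\perp$. In this open set, choose $p$ with values in $\Q(i)$ such that
\begin{equation}\label{e:proj}
\bar e_1\cdot\bar c'=e_1\cdot c'-\frac{\det(p(e_1),p(c'))}{\vol(p)}
\end{equation}
is not zero. The space $W^\perp$ is rational, of dimension at least four. Let $u\in H$ be a non-zero multiple of $\bar c'$. Let $v\in\ker p$ be non-zero and orthogonal to $e_1$ and $c'$. Then
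\[
\eta(z)=z+k(u\cdot z)v+k(v\cdot z)u
\]
belongs to $\Gamma_{c'}(k)$ and fixes $p$. So it fixes the leaf $(\gamma s)(p)=s(p)$, and $\eta s$ agrees with $s$ at $p$. The vector $\eta e_1=e_1+k(u\cdot e_1)v$ is orthogonal to $e_1$ and independent of it. We replace $\gamma$ by $\eta$.

Put $s'=\gamma s$. After a change of symplectic basis fixing $e_1$, we have $c'=\mu e_1+\nu e_2$ with $\nu\ge1$. Replace $k$ by a multiple divisible by $2\nu$, and put $m=k^2$.

\emph{Step 2: a criterion for agreement.} For $\delta\in\Gamma(k)$, the sections $\delta s$ and $\delta s'$ depend only on $c=\delta e_1$ and on $v=\delta c'$ respectively. We denote them by $s_c$ and $s'_v$.

The set $O\subset\cP^1_g$ where $s=s'$ is non-empty, open and invariant under $\Gamma_{e_1,e_2}(k)$. By Lemma \ref{l:nil} there are discs $B_1,B_2\subset\C^*$ and a number $R_0$ such that $p\in\cP^1_g$ lies in $O$ whenever $p(e_1)\in B_1$, $p(c')\in B_2$ and $\{e_1,c'\}$ is $R_0$-free. We shrink $B_1$ so that $|\det(z,z')|<1$ for $z,z'\in B_1$.

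Fix $p\in\cP^1_g$. Call a pair $(c,v)$ an \emph{edge} if:
\begin{itemize}
\item $c\equiv e_1$ and $v\equiv c'$ modulo $m$, and $c\cdot v=0$;
\item $c$ and $v$ are independent modulo every prime not dividing $k$;
\item $p(c)\in B_1$, $p(v)\in B_2$, and $\{c,v\}$ is $R_0$-free.
\end{itemize}
We claim that for an edge, $s_c(p)$ and $s'_v(p)$ are defined and equal. The vector $v^\circ=(v-\mu c)/\nu$ is integral and congruent to $e_2$ modulo $k$. The pair $(c,v^\circ)$ is a basis of a primitive isotropic sublattice. The group $\Gamma$ acts transitively on such pairs, and the stabilizer of one pair surjects onto its analogue modulo $k$. So some $\delta\in\Gamma(k)$ takes $(e_1,e_2)$ to $(c,v^\circ)$. Then $\delta c'=v$ and $\delta^{-1}p\in O$, which proves the claim.

\emph{Step 3: chains of edges.} Call $v\in\Gamma(m^3)c'$ \emph{admissible} if $p(v)\in B_2$ and $\{v\}$ is $R$-free. We show that if $R$ is large enough, independently of $p$, then any two admissible vectors $v_1,v_2$ are joined by edges:
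\[
v_1\ -\ c_1\ -\ v_1'\ -\ c^*\ -\ v_2'\ -\ c_2\ -\ v_2 .
\]
We apply Proposition \ref{p:select} three times, with modulus $m^3$. Put $n=2m^6$.

First apply case (b) to $F=\{v_i\}$, with $j=1$. As $v_i\in\Gamma(m^3)c'$, the lattice $v_i^\perp$ contains a vector congruent to $e_1$ modulo $m^3$. So we find $c_i\in v_i^\perp$, which is $n$-generic for $v_i$, with $c_i\equiv e_1$ modulo $m^3$ and $p(c_i)\in B_1$. By Lemma \ref{l:generic},
\[
nS(v_i,c_i)\subset S(v_i),\qquad nS(c_i)\subset S(\emptyset).
\]

Next apply case (a). We find $c^*$, which is $n$-generic for $c_1$ and $c_2$, with $p(c^*)\in B_1$ and
\[
c^*\equiv e_1+me_3+m^2f_1\pmod{m^3}.
\]
Then $n^2S(c_i,c^*)\subset S(\emptyset)$. Also $c_i\cdot c^*\equiv m^2$ modulo $m^3$, so $c_i\cdot c^*\ne0$.

Finally let $F=\{c_i,c^*\}$ and $u=(c^*-c_i)/m$, so that $u\equiv e_3$ modulo $m$. The map $z\mapsto(c_i\cdot z,\,u\cdot z)$ has kernel $F^\perp$. Its image has index prime to $m$ in $\Z^2$, and it sends $c'$ into $m\Z^2$. So $F^\perp$ contains a vector congruent to $c'$ modulo $m$. Case (b) applies with $j=n^2$, by our choice of $B_1$. It gives $v_i'\in F^\perp$, which is $n^3$-generic for $c_i$ and $c^*$, with $v_i'\equiv c'$ modulo $m$ and $p(v_i')\in B_2$. Then
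\[
n^5S(c_i,v_i')\subset S(\emptyset),\qquad n^5S(c^*,v_i')\subset S(\emptyset).
\]

Since $S(\emptyset)\subset S(v_1)$, all the sets that occur are $R/n^5$-free. For $R$ large this justifies the three applications, and gives the last condition for an edge. All the vectors are primitive: at primes dividing $k$ by the congruences, and at the other primes by genericity. Genericity then gives the required independence. So the six pairs are edges, and $s'_{v_1}(p)=s'_{v_2}(p)$.

\emph{Step 4: the section.} Let $\Omega\subset\cP^1_g$ be the set of periods which have an admissible vector $v$. It is open. By Step 3, $\sigma(p)=s'_v(p)$ is a well-defined section over $\Omega$, and it is $\Gamma(m^3)$-equivariant.

There is $R'$ such that $\Omega$ contains every $p\in\cP_g^1$ for which $\emptyset$ is $R'$-free. To see this, apply Proposition \ref{p:select}(a) with $c_1=c_2=0$. It gives a primitive $v\equiv c'$ modulo $m^3$, with $p(v)\in B_2$ and $nS(v)\subset S(\emptyset)$. This vector is admissible if $R'\geq nR$.

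Let $\cU$ be the complement in $\cP_g$ of the discrete periods of degree at most $R'^2$. It is large. For $p\in\cU$ of volume one, the group $S(\emptyset)$ is cyclic, or is a lattice of covolume greater than $R'^2$. Consider the set of $h\in\mathrm{SL}_2(\R)$ such that $\emptyset$ is $R'$-free for $hp$. It is the preimage of the complement, in the hyperbolic plane, of a locally finite family of disjoint closed horoballs. So it is non-empty and connected.

By Remark \ref{r:auto}, the restriction of $\sigma$ to the periods of $\cU$ for which $\emptyset$ is $R'$-free extends to a $G$-equivariant section over $\cU$. As $\cU$ is connected, this section takes values in one component over $\cC$. A translate of it is a transfer section for $M$. \qed

\subsection{Proof of Theorems \ref{t:section} and \ref{t:main}}
In genus two, the non-empty fibers of the period map on the marked Hodge bundle are connected complex curves; see \cite{McM} and \cite[Theorem 3.3]{CDF}. The forms with a double zero are discrete in each fiber. So $\cL(\cS(1,1))\to\cP_2$ is injective, and its inverse is a transfer section.

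By induction on the genus, Propositions \ref{p:step1} and \ref{p:step2} give Theorem \ref{t:section} for all strata with two zeros. Lemma \ref{l:cover} allows us to label the zeros. Composing with \eqref{e:split} then gives a transfer section for every component of every stratum with more zeros. Theorem \ref{t:main} follows by Section \ref{ss:deduce}. \qed

\section{Appendix I: proof of Proposition \ref{p:select}}

Write $A_i$, $E_i$, $n_i$ for $A_{c_i}$, $E_{c_i}$, $n_{c_i}$. Put
\[
K=F^\perp,\qquad S=S(F),\qquad K_0=\{v\in K:S\cdot v=0\},\qquad U=(W+\R F)^\perp\subset H_\R.
\]
The group $S$ is discrete; let $r$ be its rank. The lattice $K_0$ is primitive in $H$, and $p(K_0)$ is dense in a real subspace of $\K$. The kernel of $p$ is $U$, both on $K\otimes\R$ and on $K_0\otimes\R$.

\emph{Step 1: the image of $U$ in $H_\R/A_i$ has dimension at least two.} In case (a), and in case (b) with $c_1=c_2$, we have $\dim U\ge3$, and $U\cap(W+\R c_i)$ has dimension at most one. In the remaining case $W+\R F$ is symplectic of dimension four, by the formula \eqref{e:proj}. So $U\cap A_i=0$ and $\dim U\ge2$.

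\emph{Step 2: $K$ is not contained in $E_i$.} In case (a) this holds because $\dim E_i<2g$. In case (b), $K$ and $c_i$ span the hyperplane orthogonal to $c_i$, of dimension at least five. If $K\subset E_i$, then $E_i$ is this hyperplane and contains $W$. This contradicts $p(c_i)\neq0$.

\emph{Step 3: choice of a base point.} If $K_0\subset E_i$, then Step 2 shows that $p(K\cap E_i)$ lies in a proper real subspace of $\K$. Choose a ball $B'\subset B$, with a quarter of the radius, which avoids these at most two subspaces. For large $R$, the given coset contains a vector $v_0$ with $p(v_0)\in B'$. The affine lattice $Z=v_0+mK_0$ is then contained in neither $E_1$ nor $E_2$.

If $r=2$, we can also arrange that the divisibility of $p(v_0)$ in the lattice $p(K)$ divides $m$. Take a reduced basis $\alpha,\beta$ of $p(K)$; both vectors have length $O(1/R)$. We look for $p(v_0)=s\alpha+t\beta$, with $s\equiv s_0$ and $t\equiv t_0$ modulo $m$ prescribed. Consider the $t$ for which the line $\R\alpha+t\beta$ meets the concentric half of $B'$. Up to sign they include an interval $[J,(1+\theta)J]$, where $\theta>0$ depends only on $B$, and $J\to\infty$ uniformly as $R\to\infty$.

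By the prime number theorem in progressions, we can take $t=\pm\gcd(t_0,m)\,\ell$, with $\ell>m$ prime. Two consecutive allowed values of $s$ give points of $B'$, and one of them is prime to $\ell$. For that value, $\gcd(s,t)$ divides $m$.

\emph{Step 4: the greatest common divisor $d_i$ of the values of $n_i$ on $Z$ divides $m^2j$.} Let $N$ be the greatest common divisor of $n_i(v_0)$ and the values of $n_i$ on $K_0$. Then $d_i$ divides $mN$. Put $A=H\cap A_i$. Modulo $N$, both $v_0$ and $K_0$ are contained in $A$.

If $\rank K_0>\dim A_i$, then $N=1$, because $K_0$ is primitive. This inequality holds in case (a), where $\rank K_0\ge2g-w\ge w+2$. It also holds in case (b) when $r\le1$, since there $\rank K_0\ge4-r$ and $\dim A_i\le1+r$.

There remains case (b) with $r=2$. Then $A$ has rank three and is orthogonal to $K_0$, which has rank at least two. So the radical of $A/NA$ contains a free summand of rank two, and the symplectic form vanishes on $A/NA$. In particular $A\cdot v_0\subset N\Z$.

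Now $jS\subset S(c_i)\subset A+\R c_i$, and $c_i\cdot v_0=0$. So $jS\cdot v_0\subset N\Z$. Since $S$ is the dual lattice of $p(K)$, Step 3 shows that $N$ divides $jm$.

\emph{Step 5: a sieve.} This step is the usual sieve for coprime values. Let $\phi_i:Z\to H/(H\cap A_i)$ be the affine map $v\mapsto v/d_i$. It suffices to find $v\in Z\setminus(E_1\cup E_2)$, with $p(v)\in B$, such that neither $\phi_i(v)$ is divisible by $4$ or by an odd prime. Constants may now depend on all the data.

Let $Z_T$ be the set of $v\in Z$ with $p(v)\in B$ and $|v|\le T$. By Weyl's equidistribution theorem, $|Z_T|$ is asymptotic to a positive multiple of $T^{\dim U}$. For the same reason $Z_T$ equidistributes among the residue classes of $Z$ modulo any fixed integer. In particular the points in $E_1\cup E_2$ have density zero.

The values of $\phi_i$ have no common divisor. So $\phi_i$ is divisible by a prime $\ell$ with density at most $1/\ell$, and by $4$ with density at most $1/4$. By Step 1, the density is at most $1/\ell^2$ for all but finitely many $\ell$. Hence the points that satisfy our conditions at all primes up to $\ell_0$ have density at least some $\rho>0$, independent of $\ell_0$.

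To treat larger primes, choose two coordinates of $\phi_i$ whose linear parts are independent on $U$. The set $Z_T$ stays at bounded distance from $U$. So this pair of coordinates takes each value $O(T^{\dim U-2})$ times on $Z_T$. Among pairs of integers of size $O(T)$, at most $1+O(T^2/\ell_0)$ are divisible by a prime greater than $\ell_0$. These primes therefore remove a set of upper density $O(1/\ell_0)$. This is less than $\rho$ for large $\ell_0$. \qed

\section{Appendix II: proof of Lemma \ref{l:nil}}

We use the following consequence of \cite[Theorem 2.9]{GT}. Fix a compact nilmanifold of a connected and simply connected nilpotent Lie group, a non-empty open subset of it, and a degree. There is a finite set of non-trivial horizontal characters such that, along any polynomial sequence of that degree which avoids the open set, one of these characters is constant. To obtain this form, let the length of the sequence in \cite{GT} tend to infinity.

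Let $\Pi=\R e_1+\R e_2$, and let $L'$ be the lattice spanned by the $e_i,f_i$ with $i\ge3$. Let $N\subset\Sp(H_\R)$ be the group acting trivially on $\Pi$ and on $\Pi^\perp/\Pi$. It is two-step nilpotent. Its commutator subgroup is $\mathrm{Sym}^2\Pi$, and its abelianization is $\Hom(L',\Pi)$. The subgroup $N(k)=N\cap\Gamma(k)$ is a cocompact lattice.

For a real isomorphism $\lambda:\Pi\to\C$, choose $p_\lambda\in\cP^1_g$ which extends $\lambda$ and vanishes on $L'$, continuously in $\lambda$. The group $N$ acts simply transitively on $\{p\in\cP^1_g:p|_\Pi=\lambda\}$. Indeed, the abelianization translates $p|_{L'}$, and the commutator subgroup translates $(p(f_1),p(f_2))$ within the hyperplane of volume one.

So $O$ contains all points $np_\lambda$ with $\lambda\in B$ and $n\in N(k)V$. Here $B$ is a relatively compact open set of isomorphisms, and $V\subset N$ is a non-empty open set.

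We need a polynomial sequence $\gamma(t)$ in $\Sp(L')\cap\Gamma(k)$, such that the differences $\gamma(t)-\gamma(0)$ generate an additive group containing $D\cdot\mathrm{End}(L')$ for some $D\ge1$. Choose two rational bases $(u_i)$ and $(u'_j)$ in $L'$ with all $u_i\cdot u'_j\neq0$. Take the product of the transvections along all these vectors, with exponents $kt,kt^2,kt^4,\dots$ Non-zero multiples of the maps $z\mapsto(u'_j\cdot z)u_i$ occur among its non-constant coefficients, so this product will do.

Suppose that $p=np_\lambda$ is not in $O$, with $\lambda\in B$. The group $\Sp(L')$ fixes $p_\lambda$. So the polynomial sequence $\gamma(t)^{-1}n\gamma(t)$ avoids $N(k)V$. Its degree does not depend on $n$. Up to sign, its image in the abelianization is $\zeta\circ\gamma(t)$, where $\zeta=(\zeta_1,\zeta_2)=\lambda^{-1}\circ p|_{L'}$.

After clearing denominators, we obtain a non-zero pair $(l_1,l_2)$, in a fixed finite subset of $L'\times L'$, such that $\zeta_1(\gamma(t)l_1)+\zeta_2(\gamma(t)l_2)$ is constant modulo $\Z$. Hence $\zeta_1(\psi l_1)+\zeta_2(\psi l_2)\in\Z$ for all $\psi\in D\cdot\mathrm{End}(L')$.

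Let $\varphi$ be a coordinate on $L'$ which does not vanish on both $l_1$ and $l_2$. Take $\psi(z)=D\varphi(z)l$, with $l\in L'$ arbitrary. We see that the non-zero linear form
\[
\xi=\big(D\varphi(l_1),D\varphi(l_2)\big)\circ\lambda^{-1}
\]
is integral on $p(L')$. It is also integral on $p(e_1)$ and $p(e_2)$, so it lies in $S(e_1,e_2)$. Its norm is at most some $R_0$ independent of $p$. Thus $\{e_1,e_2\}$ is not $R_0$-free. \qed

\end{document}
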